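\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\aa{\mathfrak a}\def\vr{\varrho}\def\om{\omega}\def\E{\mathbb E}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cZ{\mathcal Z}
\def\sD{\mathsf D}\def\sG{\mathsf G}\def\sV{\mathsf V}\def\sY{\mathsf Y}
\def\sm{\mathsf m}\def\sn{\mathsf n}\def\sv{\mathsf v}
\def\Tr{\operatorname{Tr}}\def\tr{\operatorname{tr}}\def\fp{\operatorname{f.p.}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{The specific free energy of dilute Bose gases\\ to second order in the scattering length}
\author{Claude}
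\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We expand the free energy per unit volume of the three-dimensional dilute Bose gas, at temperatures comparable to the critical one, up to and including the order $\aa^2$ in the scattering length. The known term of order $\aa$ is followed by terms of orders $\aa^{3/2}$, $\aa^2\ln\aa$ and $\aa^2$, all with explicit coefficients. We prove matching upper and lower bounds in the thermodynamic limit. They are uniform across the phase transition and hold for all repulsive radial potentials of finite range, hard spheres included.
\end{abstract}

\section{Introduction and main result}

Let $N$ bosons move on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$ and interact through a measurable radial potential $V:\mathbb R^3\to[0,\infty]$ that vanishes for $|x|>R_0$. Their Hamiltonian
\[
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j)
\]
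is defined by its quadratic form on symmetric functions. We study the specific free energy
\[
f(\beta,\vr)=-\lim_{L\to\infty,\ N/L^3\to\vr}\frac1{\beta L^3}\ln\Tr e^{-\beta H_N}
\]
for small $\vr\aa^3$. The scattering length $\aa>0$ is given by $8\pi\aa=\inf_{w\in\dot H^1}\int(2|\nabla w|^2+V|1-w|^2)$.

For $V=0$ we denote the free energy by $f_0$. The ideal gas has critical density $\vr_{\rm c}=\zeta(3/2)(4\pi\beta)^{-3/2}$ and condensate density $\vr_0=[\vr-\vr_{\rm c}]_+$. Its fugacity $z\in(0,1]$ solves $(4\pi\beta)^{-3/2}\sum_{j\ge1}z^jj^{-3/2}=\vr-\vr_0$. We also need
\begin{gather*}
F(z)=\sum_{i,j,l\ge1}\frac{z^{i+j+l}}{\sqrt{ijl}\,(i+j)(i+l)},\\
\mathfrak s=\sum_{j\ge1}\frac1j\Big(\sum_{i=1}^{j-1}\frac1{\sqrt{i(j-i)}}-\pi\Big),\qquad
\mathfrak c=6\ln\frac34-2-\frac4\pi\mathfrak s\approx6.36 .
\end{gather*}

\begin{theorem}\label{thm:main}
There is $\delta>0$, and for every $K\ge1$ there is $C>0$, such that the following holds. If $R_0\le K\aa$, $K^{-1}\le\beta\vr^{2/3}\le K$ and $\vr\aa^3\le C^{-1}$, then
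\begin{equation}\label{eq:main}
\begin{split}
f(\beta,\vr)={}&f_0(\beta,\vr)+4\pi\aa(2\vr^2-\vr_0^2)-\frac{16\sqrt\pi}{3\beta}(\aa\vr_0)^{3/2}
+\frac{\aa^2\vr_0}{\beta^2}\big(4\ln(16\pi\beta\aa\vr_0)+\mathfrak c\big)\\
&-12\sqrt\pi\,\zeta(\tfrac12)\frac{\aa^2\vr_0^2}{\beta^{1/2}}-\frac{\aa^2F(z)}{4\pi^{5/2}\beta^{7/2}}+\mathcal R,
\end{split}
\end{equation}
where $|\mathcal R|\le C\aa\vr^2(\vr\aa^3)^{1/3+\delta}$ and $0\ln0=0$.
\end{theorem}

A small part of the proof also gives a bound without any upper restriction on $\beta$.

\begin{theorem}\label{thm:low}
For every $K\ge1$ there is $C>0$ such that $R_0\le K\aa$, $\beta\vr^{2/3}\ge K^{-1}$ and $\vr\aa^3\le C^{-1}$ imply
$f\le f_0+4\pi\aa(2\vr^2-\vr_0^2)+C\aa\vr^2(\vr\aa^3)^{1/5}$.
\end{theorem}

\noindent{\it Remarks.}
\begin{enumerate}[label=\roman*)]
\item The term of order $\aa$ is due to Seiringer \cite{Sei} (lower bound) and Yin \cite{Yin} (upper bound). Basti, Boccato, Cenatiempo and Deuchert \cite{BBCD} proved the upper bound for $V\in L^3$ and $\beta\vr^{2/3}\ge K^{-1}$ with error $\aa\vr^2(\vr\aa^3)^{1/7}$. Their result is contained in Theorem~\ref{thm:low}.
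\item The closest earlier work is by Brooks, Oldenburg and Saint Aubin \cite{BOS}. For $V\in L^1$ and all $\vr>\vr_{\rm c}$ they obtain the first three terms of \eqref{eq:main} as an upper bound, with error $\vr^{7/3-h}$ for any $h>0$. They record the expectation that the next term has order $\vr^{7/3}\ln(\vr\aa^3)$. Theorem~\ref{thm:main} identifies this term and the one after it, supplies the lower bound, and allows hard cores. For the Gross--Pitaevskii limit see \cite{BDS,CD}.
\item In the physics literature, the term with $F$ goes back to Huang, Yang and Luttinger \cite{HYL}, and the term of order $\aa^{3/2}$ to Lee and Yang \cite{LY58}. The logarithm is known from the formal matching of the gas to classical $|\phi|^4$ theory \cite{AT,PRS}.
\item Theorem~\ref{thm:main} does not cover the limit $\beta\vr^{2/3}\to\infty$, and $\delta$ has not been optimized. For expansions at the much lower temperatures $\beta^{-1}\sim\aa\vr$ see \cite{HHNST,HHST,FGJMOT}.
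\end{enumerate}

Let us describe the proof. We evaluate the grand canonical trace in coherent states. The resulting integrand is positive. It is also the partition function of a classical gas of Brownian paths of duration $\beta$, whose activity is quadratic in the coherent field $\phi$. For bounded $\phi$ the Mayer series of this gas converges, even with hard cores and in the condensed phase. Its first three terms give an explicit action for $\phi$. This step is related to the cluster functions of \cite{LY59} and to the coherent state integrals of \cite{BFKT}. Large or rapidly varying fields are removed by one application of Jensen's inequality, based on local moment bounds for the Gibbs state.

The classical integral has a massless mode. We fix the long waves $\Phi$ of the field, which are so few that their entropy is negligible, and expand around the Bogoliubov Gaussian in the background $\Phi$. The expansion is controlled from both sides by a stochastic variational formula \cite{BD,Leh}, following the approach of Barashkov and Gubinelli \cite{BG} to $\Phi^4_3$. No condensation of the Gibbs state is needed.

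Section~\ref{sec:setting} reduces Theorem~\ref{thm:main} to an expansion of the pressure. Section~\ref{sec:apriori} contains the bounds on the Gibbs state. We derive the classical action in Section~\ref{sec:action} and compute its free energy in Section~\ref{sec:classical}. Theorem~\ref{thm:low} is proved in Section~\ref{sec:low}. Two-body estimates, Gaussian computations and the evaluation of two integrals are in the appendices.

\section{Setting}\label{sec:setting}

By scaling we take $\beta=1$, so that $\aa$ is the small parameter, and we put $g=8\pi\aa$. Constants depend on $V$ only through $K$. On the bosonic Fock space, with number operator $\cN$ and kinetic energy $\mathcal K$, let
\[
\cH=\bigoplus_N(H_N-\mu N),\qquad Z=\Tr e^{-\cH},\qquad P_L(\mu)=L^{-3}\ln Z,\qquad P=\lim_{L\to\infty}P_L .
\]
We write $\langle\cdot\rangle$ for the Gibbs expectation. By the equivalence of ensembles \cite{Ru},
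\begin{equation}\label{eq:legendre}
f(1,\vr)=\sup_\mu\,(\mu\vr-P(\mu)).
\end{equation}
For $L\ge1$ and $N=\lceil L^3/\aa\rceil$, the bound $H_N\ge4\pi\aa N^2L^{-3}(1-o(1))$ of \cite{LiY} gives $H_N\ge N$. The ground state energy is superadditive in $N$, so $H_N\ge N-2L^3/\aa$ for all $N$. Using this for one half of $H_N$, and the kinetic energy for the other, we get $P_L(1/4)\le C/\aa$. Since $P_L\ge0$ is convex, for $\mu\le1/8$ the density is at most $C/\aa$, and all moments of $\cN$ are finite.

\subsection{Reduction to a finite torus}

\begin{lemma}\label{lem:finite}
For $-K\le\mu\le1/8$ and $L\ge10$ we have $|P(\mu)-P_L(\mu)|\le C/(\aa L)$.
\end{lemma}
\begin{proof}
Let $Z^{\rm D}$ be the Dirichlet partition function of a cube of side $L-1$. The torus of side $lL$ contains $l^3$ such cubes, separated by corridors of width one. Hence its partition function satisfies $\ln Z\ge l^3\ln Z^{\rm D}$.

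Conversely, take $\theta_1^2+\theta_2^2=1$ with bounded gradients, where $\theta_1$ is supported in the cubes and $\theta_2$ within distance one of the corridors. The isometry $u\mapsto\theta_1u\oplus\theta_2u$ maps the Gibbs state to a state on a tensor product of two Fock spaces. By subadditivity, its two marginals together have at least the original entropy. By the IMS formula their total kinetic energy exceeds the original one by at most $Cl^3L^2/\aa$. The interaction energy of the first marginal is at most the original one. The second has at most $Cl^3L^2/\aa$ particles on average. Comparison with the ideal gas at chemical potential $-1$ bounds its grand potential below by $-Cl^3L^2/\aa$. Thus $\ln Z\le l^3\ln Z^{\rm D}+Cl^3L^2/\aa$. Now compare $l=1$ with $l\to\infty$.
\end{proof}

If $V$ is replaced by $\min(V,j)$, then $\aa$ and $P_L$ converge monotonically as $j\to\infty$, and $P$ converges by the lemma. We may therefore assume that $V$ is bounded. From now on
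\begin{equation}\label{eq:scales}
L=\aa^{-100},\qquad \Omega=\aa^{-\varepsilon},\qquad k=\aa^{0.67}.
\end{equation}
Here $\Omega$ and $k$ are an ultraviolet and an infrared momentum scale, and $\varepsilon>0$ is a small universal number. We write $x\prec y$, or $x=O_\prec(y)$, if $|x|\le C\Omega^{C'}y$ with a universal $C'$ independent of $\varepsilon$. This absorbs powers of $\ln L$.

\subsection{Expansion of the pressure}

We parametrize $\mu$ by $\mu_0\le0$ and $r\ge0$ with $\mu_0r=0$. Let $P_0$ and $n$ be the pressure and the non-condensed density of the ideal gas at chemical potential $\mu_0$. Set
\begin{gather*}
\nu=g(2n+r),\qquad \mu=\mu_0+\nu,\qquad P_1=g\big(n^2+rn+\tfrac12r^2\big),\qquad e(r)=-\frac{(2gr)^{3/2}}{12\pi},\\
P_2=\aa^2\Big[\frac{F(e^{\mu_0})}{4\pi^{5/2}}+12\sqrt\pi\,\zeta(\tfrac12)r^2-r\big(4\ln(2gr)+\mathfrak c+2\big)\Big].
\end{gather*}

\begin{prop}\label{prop:pressure}
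With $\delta=\varepsilon/3$ we have, uniformly in $|\mu_0|,r\le K$,
\begin{equation}\label{eq:pressure}
P(\mu)=P_0+P_1-e(r)+6\aa^2r+P_2+O(\aa^{2+\delta}).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $\mu$ as a function of $\bar\vr=n+r$. Then $d\mu\ge g\,d\bar\vr$ and $d(P_0+P_1)=\bar\vr\,d\mu$. Hence $\mu\vr-P_0-P_1$ is maximal at $\bar\vr=\vr$, and
\[
\mu\vr-P_0-P_1\le f_0+\tfrac g2(2\vr^2-\vr_0^2)-\tfrac g2(\bar\vr-\vr)^2,
\]
with equality if $\bar\vr=\vr$ or if $\bar\vr,\vr\ge\vr_{\rm c}$. Apply \eqref{eq:pressure} with a larger $K$. By concavity, the supremum in \eqref{eq:legendre} is attained where $|\bar\vr-\vr|\le\aa^{1/3}$. Since $F$ and $r\ln r$ are H\"older continuous, we may evaluate $6\aa^2r+P_2$ at $\bar\vr=\vr$.

We have $|r-\vr_0|\le|\bar\vr-\vr|$, and concavity of $e$ gives
\[
e(r)-\tfrac g2(r-\vr_0)^2\le e(\vr_0)+\frac{e'(\vr_0)^2}{2g}=e(\vr_0)+4\aa^2\vr_0 .
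\]
Equality holds up to $O(\aa^{9/4})$ at $r=\vr_0+e'(\vr_0)/g$, if this number is positive. Otherwise $\vr_0\le C\aa$ and we take $\bar\vr=\vr$. Collecting the terms gives \eqref{eq:main}, with a smaller $\delta$.
\end{proof}

\subsection{Brownian paths}

Our Brownian paths have generator $\Delta$ and heat kernel $h_t$. Let $W$ be Wiener measure with a Lebesgue distributed starting point. Two paths \emph{meet} when their distance is at most $R_0$. For a time interval $I$ put
\[
\eta_I(\om,\om')=1-\exp\Big(-\int_IV(\om(s)-\om'(s))\,ds\Big),\qquad\eta=\eta_{[0,1]} .
\]
If $\int_\tau^{1-\tau}\varphi=c\tau^{-1/2}+c'+o(1)$ as $\tau\to0$, we write $\fp\int_0^1\varphi=c'$ for the finite part. The next lemma is proved in Appendix~\ref{app:two}.

\begin{lemma}\label{lem:two}
Let $I$ have length $\tau\in[\aa^2,1]$.
\begin{enumerate}[label=\roman*)]
\item There is a function $\kappa\ge1$ of the increments of a path in $I$, with $\E e^{2\kappa}\le C$, such that the set of $x$ for which $\om$ meets $x+\om'$ during $I$ has volume at most $C\aa\tau(\kappa(\om)+\kappa(\om'))$.
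\item Let $w_\tau(x)$ be the probability that two paths with initial separation $x$ meet before time $\tau$. Then $w_1(x)\le C\aa/|x|$ and $\int w_\tau w_1\le C\aa^2\sqrt\tau$.
\item For $u,\tilde u\in C^2_{\rm b}(\mathbb R^3)$ put $u[t]=(e^{2t\Delta}u)(0)$. Up to $O(\aa^3\|u\|_{C^2}\|\tilde u\|_{C^2})$,
\[
\int\tilde u\,(e^{2\Delta}-e^{2\Delta-V})u=g\int_0^1\tilde u[1-s]u[s]\,ds-g^2\fp\int_0^1\frac{dt}{(8\pi t)^{3/2}}\int_t^1\tilde u[1-s]u[s-t]\,ds .
\]
\end{enumerate}
\end{lemma}

\section{Bounds on the Gibbs state}\label{sec:apriori}

In this section $-K\le\mu\le C\aa$. For $\mathbf x\in\Lambda^j$ put $a_{\mathbf x}=a_{x_1}\cdots a_{x_j}$ and $\Gamma_j(\mathbf x,\mathbf y)=\langle a^*_{\mathbf y}a_{\mathbf x}\rangle$.

We use the Feynman--Kac representation \cite{Gin}. In it, $Z$ is the partition function of a gas of Brownian loops of integer duration. Each \emph{leg}, that is, each piece between consecutive integer times, carries a factor $e^\mu$, and each pair of legs a factor $1-\eta$. The quantity $Z\Gamma_j(\mathbf x,\mathbf y)$ is obtained by adding $j$ open paths of positive integer durations that join $\mathbf x$ to a permutation of $\mathbf y$. Omitting factors $1-\eta$ gives upper bounds.

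\begin{lemma}\label{lem:moments}
For every $j$ and small $\aa$ we have $0\le\Gamma_j\le C_j$.
\end{lemma}
\begin{proof}
Let $t=\lceil1/\aa\rceil$, so that $e^{\mu t}\le C$. Let $\square$ be a cube of side $\sqrt t$, and $N_\square$ the number of particles in it.

\emph{Step 1.} Fix $D\ge1$ and $m\ge2$. Consider $m$ independent Brownian bridges of duration one in $\mathbb R^3$, which start in a common unit cube and have displacements at most $D$. Let $I=[\frac13,\frac23]$. Lemma~\ref{lem:two}~iii), rescaled and applied to heat kernels, gives $\E\eta_I\ge c_D\aa$ for each pair. On $I$ the law of each bridge has a bounded density with respect to $W$. By part i), the product of the $\eta_I$ of two different pairs therefore has expectation $O(\aa^2)$. Bonferroni's inequality gives, for small $\aa$,
\begin{equation}\label{eq:group}
\E\prod_{\rm pairs}(1-\eta)\le e^{-c_D\aa m^2/8}.
\end{equation}

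\emph{Step 2.} We claim that for each $\theta>0$ there is $C_\theta$ with the following property. If $j=\lceil C_\theta\sqrt t\rceil$ independent paths of duration $t$ start anywhere in $\square$, then the product of $1-\eta$ over all pairs of their legs has expectation at most $\theta^j$.

Lift the paths to $\mathbb R^3$ and condition on their positions at integer times. Call a path good if these positions stay within $D\sqrt t$ of $\square$ and at least half of its legs have displacement at most $D$. A path is bad with probability at most $q_D$, where $q_D\to0$ as $D\to\infty$. So at least $j/2$ paths are good, except with probability $(4q_D)^{j/2}$. In that case $jt/4$ legs of displacement at most $D$ start in at most $C_Dt^{3/2}$ unit cubes. If $C_\theta\ge8mC_D$, we can form $jt/(8m)$ disjoint groups to which \eqref{eq:group} applies. The expectation is thus at most $(4q_D)^{j/2}+e^{-c_Dmj/64}$. Choose first $D$ and then $m$.

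\emph{Step 3.} With this $j$, let $\|\cdot\|_j$ be the $L^j$ norm for the loop gas. Write $N_\square=N'+N''$, where $N'$ counts particles on loops of duration at most $2t$. The correlation functions of these loops are bounded by those of the free loop gas, and $\sum_{l\le2t}e^{\mu l}h_l\le C$. Hence $\langle e^{N'/t}\rangle\le e^{C\sqrt t}$, and $\|N'\|_j\le C(t^{3/2}+jt)$.

There are at least $[N''-5jt]_+^j$ ordered $j$-tuples of the remaining particles in $\square$ whose mutual distances along the loops exceed $2t$. Around each particle of such a tuple, cut out the segment $\om_i:[-t,t]\to\Lambda$ of its loop. We omit the interaction of the segments with the rest, and denote their own interaction factor by $\mathcal U$. This gives
\[
\langle[N''-5jt]_+^j\rangle\le e^{2\mu tj}\int\prod_iW(d\om_i)\,1_\square(\om_i(0))\;\mathcal U\;\Gamma_j(\boldsymbol\om(t),\boldsymbol\om(-t)).
\]
By $2\Gamma_j(\mathbf x,\mathbf y)\le\Gamma_j(\mathbf x,\mathbf x)+\Gamma_j(\mathbf y,\mathbf y)$ and time reversal, we may replace both arguments by $\boldsymbol\om(-t)$. Step 2, applied on $[0,t]$, bounds the result by
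\[
(e^{2\mu t}\theta)^j\int\Gamma_j(\mathbf x,\mathbf x)\prod_i(h_t*1_\square)(x_i)\,d\mathbf x\le(e^{2\mu t}\theta)^j\|N_\square\|_j^j .
\]
The last step uses Minkowski's inequality and translation invariance. Choosing $\theta$ with $e^{2\mu t}\theta\le1/2$, we obtain $\|N_\square\|_j\le Ct^{3/2}$. The same bound follows for all lower moments.

\emph{Step 4.} Now fix $j$. In $\Gamma_j(\mathbf x,\mathbf y)$, drop the interactions of every open path of duration at most $2t$. Each such path contributes at most $C$. For each of the $l$ longer paths, drop the interactions of its first and last $t$ legs. These paths contribute at most $C^l(e^{t\Delta}\Gamma_le^{t\Delta})(\mathbf x',\mathbf y')$, where $\mathbf x',\mathbf y'$ are their endpoints. By the Gaussian decay of $h_t$, this is at most $C^l(t^{-3/2}\|N_\square\|_l)^l\le C^l$.
\end{proof}

\begin{lemma}\label{lem:tail}
With $n_p=a_p^*a_p$ we have $\sum_{|p|>\Omega}\langle n_p\rangle\le C\aa^2\Omega^{-1/2}L^3$ and $\langle\mathcal K\rangle\le CL^3$.
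\end{lemma}
\begin{proof}
The entropy is at most $\langle\mathcal K/2+\cN\rangle+CL^3$. Together with $\ln Z\ge0$ and $\langle\cN\rangle\le CL^3$, this gives the second claim.

Consider the operator
\[
R_x(s)=e^{s\mu}e^{-s\cH}a(h_s(x-\cdot))-a_xe^{-s\cH}.
\]
Its kernel is nonnegative. In the Feynman--Kac formula it contains a distinguished path $\om$ ending at $x$, with the factor $1-\prod_i(1-\eta_{[0,s]}(\om,\om_i))\le\sum_i\eta_{[0,s]}(\om,\om_i)$. Nonnegativity of $R_x(1-\sigma)$, normal ordering and Lemma~\ref{lem:moments} give, for $\sigma\le1/2$,
\begin{equation}\label{eq:displaced}
Z^{-1}\Tr\big(e^{-\sigma\cH}a_{\mathbf x}e^{-(1-\sigma)\cH}a^*_{\mathbf y}\big)\le C_j\Big\langle\prod_ia(h_{1-\sigma}(x_i-\cdot))\,a^*_{\mathbf y}\Big\rangle\le C_j .
\end{equation}
Take $s=1/\Omega$. Multiply the definition of $R_x(s)$ on the right by $e^{-(1/2-s)\cH}$, take the Fourier transform in $x$, and sum the squared Hilbert--Schmidt norms over $|p|>\Omega$. With \eqref{eq:displaced} we find
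\[
\sum_{|p|>\Omega}\langle n_p\rangle\le Ce^{-2\Omega}L^3+\frac2Z\int\Tr\big(R_x(s)^*R_x(s)e^{-(1-2s)\cH}\big)dx .
\]
In the last term, a path on $[-s,s]$ meets one partner before time zero and one after it. Drop the other interactions of these two or three paths during $[-s,s]$, and use \eqref{eq:displaced}. Equal partners contribute at most $CL^3\int w_s^2\le CL^3\aa^2\sqrt s$. Different partners contribute at most $CL^3(\aa s)^2$.
\end{proof}

\section{The classical action}\label{sec:action}

Let $\fint=L^{-3}\int_\Lambda$. The norms $\|\cdot\|_q$, $\|\cdot\|=\|\cdot\|_2$ and the real inner product $\langle\cdot,\cdot\rangle$ refer to $\fint$, whereas $\|\cdot\|_{L^q}$ refers to Lebesgue measure. Put $T=e^{\Delta+\mu_0}$ and $A=1-T$. For a complex field $\phi$ and $s\in[0,1]$ set
\[
\psi_s=T^s\phi,\qquad\tilde\psi_s=T^{1-s}\bar\phi,\qquad
\sv=\tfrac g2\tilde\psi^2\psi^2-\nu\tilde\psi\psi,\qquad\cV(\phi)=\int_0^1ds\fint\sv_s ,
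\]
\begin{align*}
\cV_2(\phi)={}&\int_0^1dt\int_t^1ds\fint(\partial_\psi\sv)_s\,T^t(\partial_{\tilde\psi}\sv)_{s-t}\\
&+\frac{g^2}2\fp\int_0^1\frac{e^{2\mu_0t}\,dt}{(8\pi t)^{3/2}}\int_t^1ds\fint\tilde\psi_s^2\,e^{t\Delta/2}\psi_{s-t}^2 .
\end{align*}
Both functionals are real, by time reversal, and are continuous polynomials on $C^2(\Lambda)$. Let $\cZ(\phi)>0$ be the expectation of $e^{-\cH}$ in the unnormalized coherent vector $\bigoplus_N\phi^{\otimes N}/\sqrt{N!}$.

\subsection{The Mayer expansion}

\begin{lemma}\label{lem:mayer}
Let $M\ge1$, $\|\phi\|_{C^2}\le M$ and $\nu\le C\aa M^2$, with $\aa M^2$ small. Then
\[
L^{-3}\ln\cZ(\phi)=\langle\phi,T\phi\rangle-\cV(\phi)+\cV_2(\phi)+O(\aa^{11/5}M^6+\aa^3M^8).
\]
\end{lemma}
\begin{proof}
With the complex measure $\mathsf z(d\om)=e^{\mu_0}\phi(\om(0))\bar\phi(\om(1))W(d\om)$ we have
\[
\cZ(\phi)=\sum_N\frac{e^{\nu N}}{N!}\int\prod_i\mathsf z(d\om_i)\prod_{i<j}(1-\eta(\om_i,\om_j)).
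\]
We use \cite[Theorem~1]{Ue}: if $0\le\eta\le1$ and an activity $\mathsf z'$ satisfies $\int|\mathsf z'|(d\om')\eta(\om,\om')e^{\kappa(\om')}\le\kappa(\om)$, then the Mayer series for the logarithm converges, and the sum of its absolute values is at most $\int e^\kappa d|\mathsf z'|$. By Lemma~\ref{lem:two}~i) this applies to $\mathsf z'=\lambda\mathsf z$ for $|\lambda|\le c/(\aa M^2)$. So the terms of order four and higher sum to $O(\aa^3M^8L^3)$. The first three terms are
\begin{equation}\label{eq:mayer}
e^\nu\int d\mathsf z-\frac{e^{2\nu}}2\iint\eta\,d\mathsf z^{2}+\frac{e^{3\nu}}2\int\mathsf z(d\om)\Big(\int\eta(\om,\cdot)\,d\mathsf z\Big)^2-\frac{e^{3\nu}}6\iiint\eta_{12}\eta_{13}\eta_{23}\,d\mathsf z^{3}.
\end{equation}
Here $\int d\mathsf z=L^3\langle\phi,T\phi\rangle$. In the double integral the centre of mass moves freely, with generator $\Delta/2$. Lemma~\ref{lem:two}~iii) evaluates the relative motion, with total error $O(\aa^3M^4L^3)$. Paths that meet two periodic images contribute $O(e^{-cL^2})$.

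For the other terms, divide $[0,1]$ into intervals $I_j$ of length $\tau=\lceil1/\aa\rceil^{-1}$. Consider the triangle, and choose a meeting time for each of its three pairs. The configurations in which these times lie within $2\tau$ of each other have $W^{\otimes3}$-measure at most $C\tau^{-1}(\aa\tau)^2L^3$. Otherwise, up to time reversal, one pair meets at least $\tau$ after the first time by which the other two pairs have both met. By the strong Markov property this has measure at most $C\aa^2L^3\sup(h_{2\tau}*w_1)\le C\aa^3\tau^{-1/2}L^3$. The triangle is therefore $O(\aa^{5/2}M^6L^3)$.

Next we prove a quantitative law of large numbers for the Wiener sausage (cf.\ \cite{Sp}). With norms taken for the probability measure $L^{-3}W(d\om)$,
\begin{equation}\label{eq:lln}
\int\eta(\om,\cdot)\,d\mathsf z=g\int_0^1(\tilde\psi_s\psi_s)(\om(s))\,ds+O_{L^2}(\aa^{6/5}M^2).
\end{equation}
We have $\sum_j\eta_{I_j}-\eta=\sum_j\eta_{I_j}\eta_{I_{>j}}$, where $I_{>j}$ is the union of the later intervals. By Lemma~\ref{lem:two}, the $W(d\om')$-integral of this function is $O(\aa^2\tau^{-1/2})$ in $L^1$ and $O(\aa)$ in $L^6$. It is thus $O(\aa^{6/5})$ in $L^2$, and we may replace $\eta$ by $\sum_j\eta_{I_j}$.

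On $I_j=[s,s+\tau]$ the marginal of $\mathsf z$ is $e^{\mu_0\tau}\psi_s(\om'(s))\tilde\psi_{s+\tau}(\om'(s+\tau))W(d\om')$. If the paths meet, this weight equals $(\tilde\psi_s\psi_s)(\om(s))$ up to $CM^2(\aa+\operatorname{osc}_{I_j}\om+\operatorname{osc}_{I_j}\om')$. These errors sum to $O_{L^2}(\aa\sqrt\tau M^2)$. The variables $\int\eta_{I_j}(\om,\cdot)\,dW$ depend only on the increments of $\om$ in $I_j$ and are $O_{L^2}(\aa\tau)$. Their mean is $g\tau+O(\aa^2\sqrt\tau)$, by Lemma~\ref{lem:two}~iii) rescaled, with $u=\tilde u=1$. Their weighted fluctuations are martingale differences and sum to $O_{L^2}(\aa\sqrt\tau M^2)$. This proves \eqref{eq:lln}.

Finally we expand the exponentials in \eqref{eq:mayer}. The terms of first order in $(g,\nu)$ give $-L^3\cV$. Those of second order give the finite part in $L^3\cV_2$, and
\[
\frac12\int\mathsf z(d\om)\Big(\int_0^1(g\tilde\psi_s\psi_s-\nu)(\om(s))\,ds\Big)^2 .
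\]
By the Markov property, this is the first term of $L^3\cV_2$.
\end{proof}

\subsection{Removal of large fields}

Let $\cB$ be the span of the plane waves with $|p|_\infty\le\Omega$, and $\Pi$ the projection onto it. Let $d\phi=\prod d^2z/\pi$ in orthonormal coordinates on $\cB$, and $\cD=\{\phi\in\cB:\|\phi\|_\infty\le\Omega^3\}$. By Bernstein's inequality, $\|\phi\|_{C^2}\prec1$ on $\cD$.

\begin{prop}\label{prop:classical}
For $|\mu_0|,r\le K$,
\[
P_L(\mu)=L^{-3}\ln\int_\cD\exp\big(-L^3[\langle\phi,A\phi\rangle+\cV(\phi)-\cV_2(\phi)]\big)\,d\phi+O(\aa^{2+\delta}).
\]
\end{prop}
\begin{proof}
Coherent states resolve the projection onto the Fock space over $\cB$, so
\begin{equation}\label{eq:easy}
Z\ge\int_\cB e^{-L^3\|\phi\|^2}\cZ(\phi)\,d\phi .
\end{equation}
Restricting to $\cD$ and applying Lemma~\ref{lem:mayer} gives one inequality.

For the other, use the orthonormal basis $(e_x)$ of $\cB$ formed by the normalized Dirichlet kernels centred on a grid of spacing comparable to $1/\Omega$. It satisfies $\|e_x\|_{L^1}\le C\ln^3L$ and $\sum_x|e_x|\le C\Omega^{3/2}\ln^3L$. Hence $\phi=\sum z_xe_x$ lies in $\cD$ if all $|z_x|^2\le\Omega$. Let $\phi'\perp\cB$ have plane wave coordinates with moduli $(L|p|)^{-10}$ and independent uniform phases. Then $\|\phi'\|_{C^2}\le\aa^{10}$. Integrating mode by mode,
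\[
\E\int_{|z_x|^2\le\Omega}e^{-L^3\|\phi\|^2}\cZ(\phi+\phi')\,d\phi=Z\langle\mathcal T\rangle,\qquad
\mathcal T=\prod_x\vartheta(n_x)\prod_{|p|_\infty>\Omega}\frac{(L|p|)^{-20n_p}}{n_p!},
\]
where $n_x=a^*(e_x)a(e_x)$ and $\vartheta(l)=\frac1{l!}\int_0^\Omega u^le^{-u}du$. By Lemma~\ref{lem:mayer}, the left side equals the integral in the proposition, taken over a subset of $\cD$, up to a factor $\exp O(\aa^{2+\delta}L^3)$. By Jensen's inequality it remains to bound $\langle-\ln\mathcal T\rangle$. The factors of $\mathcal T$ commute.

We have $-\ln\vartheta(l)\le Ce^{-c\Omega}+Cl^2\,1(l>\Omega/2)$, and Lemma~\ref{lem:moments} gives $\langle n_x^j\rangle\le C_j\ln^{6j}L$ for every $j$. So the first product contributes $O(\aa^{10}L^3)$. The second contributes at most the expectation of $\sum_{|p|>\Omega}n_p(\ln\cN+20\ln(L|p|))$. Use $\ln\cN\le10\ln L+L^{-10}\cN$ and $\ln(L|p|)\le2\ln L+p^2/L^2$. Lemmas~\ref{lem:moments} and~\ref{lem:tail} bound this contribution by $C\aa^2\Omega^{-1/2}L^3\ln L$.
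\end{proof}

\section{Free energy of the classical field}\label{sec:classical}

\subsection{Fixing the long waves}

We treat two cases.
\begin{enumerate}[label=(\Roman*)]
\item $\mu_0=0$. Let $R(p)=k^2\theta_0(p/k)$, where $0\le\theta_0\le1$ is smooth and radial, equals one for $|p|\le1$ and vanishes for $|p|\ge2$. A \emph{background} is a field $\Phi$ with momenta $|p|\le2k$ and $\|\Phi\|_\infty\le C\Omega^3$.
\item $\mu_0\le-k^2$. Let $R=0$. The only background is $\Phi=0$.
\end{enumerate}
On $\cB$ put $A_+=A+R$, $G_0=A_+^{-1}$ and $\|u\|_+^2=\langle u,A_+u\rangle$. For $u\in\cB$ and $s\in[0,1]$,
\[
\|\nabla u\|+k\|u\|+\|(1-T^s)u\|\prec\|u\|_+,\qquad\|\nabla\Phi\|_\infty\prec k,\qquad\|(1-T^s)\Phi\|_\infty\prec k^2 .
\]
Let $\E_0$ refer to the Gaussian field $\chi\in\cB$ with density proportional to $e^{-L^3\|\chi\|_+^2}$, and set
\[
\mathcal F(\Phi)=\langle\Phi,A\Phi\rangle-L^{-3}\ln\E_0\big[1_\cD(\Phi+\chi)\,e^{-L^3(\cV-\cV_2)(\Phi+\chi)}\big].
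\]

\begin{prop}\label{prop:background}
Let $\mathcal F_*=-P_1+e(r)-6\aa^2r-P_2$. Every background satisfies $\mathcal F(\Phi)\ge\mathcal F_*-C\aa^{2+\delta}$. Some constant background satisfies $\mathcal F(\Phi)\le\mathcal F_*+C\aa^{2+\delta}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:pressure}]
We have $-L^{-3}\sum_{|p|_\infty\le\Omega}\ln A_+(p)=P_0+O_\prec(k^3)$, and $k^3=\aa^{2.01}$. Case (II) now follows from Lemma~\ref{lem:finite} and Propositions~\ref{prop:classical} and~\ref{prop:background}.

In case (I), $\langle\phi,A\phi\rangle\le\|\phi-\Phi\|_+^2$ for constant $\Phi$, which gives the lower bound on $P$. For the upper bound let $\theta=R/A_+$. Its convolution kernel is bounded in $L^1$, so $\theta\phi$ is a background for $\phi\in\cD$. Since $A\theta^2+A_+(1-\theta)^2\le A$,
\[
\langle\phi,A\phi\rangle\ge\langle\theta\phi,A\theta\phi\rangle+\|\phi-\theta\phi\|_+^2 .
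\]
The backgrounds have an $\aa^{10}$-net in the supremum norm with at most $\exp(Ck^3L^3|\ln\aa|)$ elements. Replace $\theta\phi$ by a nearest element and sum over the net. This gives $P\le P_0-\inf\mathcal F+O(\aa^{2+\delta})$.

It remains to consider $-k^2<\mu_0<0$. For $\mu_0\in[-2k^2,0]$ we have $n=\vr_{\rm c}+O(k)$, so the right side of \eqref{eq:pressure} is affine in $\mu$ up to $O(\aa^{2+\delta})$. The formula holds at $\mu_0=-2k^2,-k^2,0$, and the corresponding values of $\mu$ have comparable spacings. Convexity of $P$ extends it to $(-k^2,0)$.
\end{proof}

\subsection{The Bogoliubov field}

Fix a background. We identify $\mathbb C$ with $\mathbb R^2$, so that $\Phi\cdot\chi=\operatorname{Re}\bar\Phi\chi$. Write $\iint=\int_0^1ds\fint$ and
\[
\chi_s=T^s\chi,\quad\tilde\chi_s=T^{1-s}\bar\chi,\quad\ell_s=\bar\Phi\chi_s+\Phi\tilde\chi_s,\quad q_s=\tilde\chi_s\chi_s,\quad b=|\Phi|^2-r .
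\]
Let $\wick{\,\cdot\,}_n$ be the Wick ordering in which $\tilde\chi_s\chi_s$ contracts to $n$ and the other pairs contract to zero. Replacing $T^s\Phi$ by $\Phi$ costs $O_\prec(gk^2)$ on $\cD$. By the choice of $\nu$, it turns $\cV(\Phi+\chi)$ into
\[
\cV_\Phi(\chi)=-P_1+\frac g2\iint\wick{(b+\ell_s+q_s)^2}_n .
\]
We make this replacement in $\mathcal F$. Define
\begin{gather*}
Q=\frac g2\iint\ell_s^2,\qquad Q_0=\frac g2\fint\ell_{1/2}^2=\langle\chi,\sm\chi\rangle,\qquad\sm=2g\,\Pi T^{1/2}\Phi\Phi^{\rm t}T^{1/2}\Pi,\\
U_2=Q-Q_0,\qquad U_3=g\iint\ell_sq_s,\qquad U_4=\frac g2\iint q_s^2 .
\end{gather*}
Let $\|\chi\|_*^2=\|\chi\|_+^2+Q_0(\chi)$, and let $X$ be Gaussian with density proportional to $e^{-L^3\|X\|_*^2}$. Its covariance is $G/2$, where $G=(A_++\sm)^{-1}$. Plain colons denote Wick ordering for $X$. We put
\begin{gather*}
U=\wick{U_2+U_3+U_4},\qquad\sV(\cdot)=\tfrac12L^3\operatorname{Var}(\cdot),\\
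\cL=-L^{-3}\ln\E_0e^{-L^3Q_0},\qquad\cS=\sV(U)+\E\cV_2(\Phi+X)-\E U_2(X).
\end{gather*}

The operator $D=G_0-G$ satisfies $0\le D\le G_0-(A_++\|\sm\|)^{-1}$, with $\|\sm\|\prec g$. Hence
\begin{equation}\label{eq:D}
\sup|D(x,y)|\prec g^{1/2},\qquad\|ADA\|\prec g .
\end{equation}
Consider the $2\times2$ matrix $\sD(x)=\frac n2-\operatorname{Cov}X_{1/2}(x)\prec g^{1/2}$. At $s=1/2$ it is the difference between the contractions in the two Wick orderings. By \eqref{eq:D} and Cauchy--Schwarz, this holds for all $s$ up to $O_\prec(g^{3/4})$.

Let $d(s)=\sqrt{2gs}/(8\pi)$, so that $e'=-2gd$. Let
\[
\cE_0=g^2+\|\nabla\Phi\|^2+k^2\|b\|^2 .
\]
The following lemma is proved in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:gauss}
We have $\sV(U)\prec g^2$ and
\begin{equation}\label{eq:gauss}
\cL-gn\|\Phi\|^2-\cS\ge\fint e(|\Phi|^2)-P_2+O_\prec(\aa^{0.01}\cE_0)+O(\aa^{2+\delta}),
\end{equation}
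with equality for constant $\Phi$. Moreover $\sD=d(|\Phi|^2)\Phi\Phi^{\rm t}/|\Phi|^2+\sD_1$, where
\begin{equation}\label{eq:D1}
\|\sD_1\|\prec k+g^{3/4}k^{-3/2}\|\nabla\Phi\|,\qquad\|\sD_1\Phi\|\prec g^{3/4}+g^{3/4}k^{-3/2}\|\nabla\Phi\| .
\end{equation}
\end{lemma}

Realize $X$ as the value at time one of a Brownian motion in a filtration $(\mathcal G_t)$. Define $\xi_t\in\cB$ by $2\langle\xi_t,h\rangle_*=\E[U'(X)h\,|\,\mathcal G_t]$ for all $h\in\cB$. Put $Y=\int_0^1\xi_t\,dt$ and $y=\Phi\cdot Y_{1/2}$. Then $\E Y=0$, and the Clark--Ocone formula gives
\begin{equation}\label{eq:CO}
\E\|Y\|_*^2\le\E\int_0^1\|\xi_t\|_*^2\,dt=\sV(U)\prec g^2 .
\end{equation}
For a field $\Xi$ let $[\Xi]_\sigma=\|\nabla(\sigma^2-\Delta)^{-1}\Xi\|_\infty+\sigma\|(\sigma^2-\Delta)^{-1}\Xi\|_\infty$. Integration by parts gives
\begin{equation}\label{eq:duality}
\Big|\fint\Xi h\Big|\le[\Xi]_\sigma(\|\nabla h\|_1+\sigma\|h\|_1).
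\end{equation}

\begin{lemma}\label{lem:stoch}
Let $X^\sharp$ stand for $X_s$ or $\tilde X_s$. Outside an event whose probability is smaller than any power of $\aa$, we have $\|X\|_\infty\le\Omega^2$ and, uniformly in $s$,
\[
[X^\sharp]_{\sqrt g}\prec g^{-1/4},\qquad[\wick{X^\sharp X^\sharp}]_k\prec1,\qquad[\ell_s(X)]_k\prec g^{-1/4},\qquad[y]_k\prec g^{3/4}k^{-3/2}.
\]
\end{lemma}
\begin{proof}
All fields have momenta $O(\Omega)$ and lie in Wiener chaoses of order at most three. By hypercontractivity and a union bound over a polynomially fine grid in $(x,s)$, it suffices to bound pointwise variances. That of $X(x)$ is $O(\Omega^3)$. The variance of a Wick polynomial increases with the covariance, and $G\le G_0$.

Split the kernels in $[\cdot]_\sigma$ into dyadic pieces $\varphi$ at momenta $\lambda\ge\sigma$, the lowest piece covering $|p|\le2\sigma$. Then $\|\varphi\|_{L^2}^2\le C\lambda$. For $X^\sharp$ each piece has variance $\prec\lambda^{-1}\le g^{-1/2}$. For the Wick squares each has variance $\prec1$, since the convolution of the symbols obeys $G_0*G_0\prec(|p|+k)^{-1}$. For $\ell_s(X)$ we have two bounds. First, $\|\ell_s(h)\|\prec g^{-1/2}\|h\|_*$ gives $\lambda/g$. Second, for $\lambda\ge\sqrt g$ we get $\lambda^{-1}$, because multiplication by $\Phi$ shifts momenta by at most $2k\ll\sqrt g$. In both ranges the variance is $\prec g^{-1/2}$.

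For $y$ we use
\[
L^3\,\E|U'(X)h|^2\prec g^2k^{-3}\|h\|_+^2 .
\]
Indeed, the cubic and quartic terms contribute $O_\prec(g^2k^{-1}\|h\|^2)$. The identity $U_2=\frac g2\iint(\ell_s-\ell_{1/2})(\ell_s+\ell_{1/2})$ shows that the quadratic term contributes $O_\prec(g^2k^{-2}\|h\|_+^2)$. Thus the covariance of $Y$ is at most $O_\prec(g^2k^{-3})$ times that of $X$, and the variance bound for $\ell_{1/2}(X)$ gives the one for $y$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:background}}

Let $\cW(\chi)=\cV_\Phi(\chi)-\cV_2(\Phi+\chi)-Q_0(\chi)$. For an adapted process $u_t\in\cB$ put
\[
v=\int_0^1u_t\,dt,\qquad J(u)=\langle\Phi,A\Phi\rangle+\cL+\E\Big[\cW(X+v)+\int_0^1\|u_t\|_*^2\,dt\Big].
\]
We use the following result \cite[Proposition~1 and Theorem~2]{Leh}, which goes back to F\"ollmer. The entropy of the law of $X+v$ relative to that of $X$ is at most $L^3\E\int\|u_t\|_*^2dt$. Every law of finite relative entropy arises in this way with equality, on a suitable filtered space.

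By the Gibbs variational principle, $\mathcal F(\Phi)=J(u)$ for some $u$ with $\Phi+X+v\in\cD$ almost surely. We shall evaluate $J$ for this drift, and also for $u=-\xi$ when $\Phi$ is constant. In the second case translation invariance and \eqref{eq:CO} give
\begin{equation}\label{eq:Y}
\E|Y(x)|^2\prec g^2k^{-2}.
\end{equation}
In both cases, therefore, $\|v\|_\infty\prec1$ outside an event as in Lemma~\ref{lem:stoch}. All moments of $\|v\|_\infty$ are polynomially bounded, so these exceptional events can be ignored.

Set $B=|\Phi+v|^2-r$ and
\[
\cE=g^2+\|\nabla\Phi\|^2+\E\big(\|v\|_+^2+g\|B\|^2\big).
\]
Since $B-b\prec|v|$ and $k^2\le g$, we have $\cE_0\prec\cE$. A term is \emph{negligible} if its expectation is $O_\prec(\aa^{0.01}\cE)+O(\aa^{2+\delta})$, and $\simeq$ means equality up to such terms. We use repeatedly that $g\le\cE^{1/2}$, and that
\[
(g/k)^{1/2},\quad g^{3/4}k^{-1},\quad g^{7/4}k^{-5/2},\quad kg^{-1/2}\quad\text{are all }O(\aa^{0.07}).
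\]

\emph{Step 1: expansion in $v$.} Put $\Psi_s=\Phi+v_s$, $\tilde\Psi_s=\bar\Phi+\tilde v_s$ and $B_s=\tilde\Psi_s\Psi_s-r$. Then $\|B_s-B\|\prec\|v\|_+$ and $\|\nabla B_s\|\prec\|\nabla\Phi\|+\|v\|_+$. The integrand of $\cV_\Phi(X+v)$ is
\[
\tfrac g2\,\wick{(B_s+\tilde\Psi_sX_s+\Psi_s\tilde X_s+\tilde X_sX_s)^2}_n .
\]
Subtract its value at $v=0$ and sort by the degree in $X$.

Degree zero gives $\frac g2(B_s^2-b^2)$, where $B_s$ may be replaced by $B$ at cost $O_\prec(g^{1/2}\cE)$.

Degree one gives
\[
g\,\ell_s(v)\ell_s(X)+g\,q_s(v)\ell_s(X)+gB_s(\tilde v_sX_s+v_s\tilde X_s).
\]
The first term integrates to $Q'(X)v$. The other two contribute $O_\prec(g^{3/4}k^{-1}\cE)$, by \eqref{eq:duality} and Lemma~\ref{lem:stoch}.

In degree two we pass to the Wick ordering for $X$. The ordered terms linear in $v$ give $(\wick{U_3})'(X)v$. Those quadratic in $v$ contribute $O_\prec(gk^{-1}\cE)$, again by Lemma~\ref{lem:stoch}. The contractions give $-g\fint[(B-b)\tr\sD+4v\cdot\sD\Phi]$, up to the negligible error $O_\prec(g^{3/2}\|v\|^2+g^{7/4}\|v\|+g^{3/2}\|v\|_+)$.

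Degree three gives $(\wick{U_4})'(X)v$, and terms $g\iint cX^\sharp v^\sharp$ with deterministic $c\prec g^{1/2}$. The norm of $gcX^\sharp$ dual to $\|\cdot\|_+$ has mean square $\prec g^3L^{-3}\Tr G_0^2\prec g^3/k$. So these terms are negligible.

Finally, $\cV_2$ changes by $O_\prec(g^2\|v\|)$. Altogether,
\[
\cW(X+v)\simeq\cW(X)+U'(X)v-Q_0(v)+g\fint\big[\tfrac12(B^2-b^2)-(B-b)\tr\sD-4v\cdot\sD\Phi\big].
\]
The same change of Wick ordering shows that
\[
\E\cW(X)\simeq-P_1-gn\|\Phi\|^2+\E U_2-\E\cV_2+g\fint\big[\tfrac12b^2-b\tr\sD+\tfrac12(\tr\sD)^2+\tr\sD^2\big].
\]

\emph{Step 2: the local terms.} Since $u$ is adapted, \eqref{eq:CO} gives
\[
\E\Big[U'(X)v+\int_0^1\|u_t\|_*^2dt\Big]=\E\int_0^1\|u_t+\xi_t\|_*^2dt-\sV(U).
\]
Insert this and \eqref{eq:gauss} into $J$. By \eqref{eq:D1} all terms containing $\sD_1$ are negligible. The largest is $g\fint v\cdot\sD_1\Phi$, which contributes $O_\prec(g^{7/4}k^{-5/2}\cE)$. With $d_\Phi=d(|\Phi|^2)$, the remaining local integrand is
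\[
e(|\Phi|^2)-4gd_\Phi\,\Phi\cdot v+\tfrac g2B^2-gBd_\Phi+\tfrac32gd_\Phi^2 .
\]
Write $d=d(r)$. Since $\Psi\mapsto|\Psi|^3$ is $C^2$, the first two terms equal $e(r+B)+O_\prec(g^{3/2}|v|^2)$. Moreover $e(r+B)=e(r)-2gdB+O(g^{3/2}|B|^{3/2})$. Replacing $d_\Phi$ by $d$ in the other terms costs $O(g^{3/2}|B||b|^{1/2}+g^2|b|)$. By H\"older's inequality all these errors are negligible. The integrand becomes $e(r)-3gd^2+\frac g2(B-3d)^2$, and $3gd^2=6\aa^2r$. Up to negligible terms, therefore,
\begin{equation}\label{eq:J}
J(u)\ge\mathcal F_*+\langle\Phi,A\Phi\rangle+\E\Big[\int_0^1\|u_t+\xi_t\|_*^2dt-Q_0(v)+\tfrac g2\|B-3d\|^2\Big],
\end{equation}
with equality for constant $\Phi$.

\emph{Step 3: completing the square.} The time integral is at least $\|v+Y\|_+^2+Q_0(v+Y)$, with equality if $u=-\xi$. We have
\[
Q_0(v+Y)-Q_0(v)=4g\langle\Phi\cdot v_{1/2},y\rangle+2g\|y\|^2 .
\]
Since $\E g\|y\|^2\prec g^2$, we may replace $v_{1/2}$ by $v$. Then $2\Phi\cdot v=B-b-|v|^2$ yields
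\[
Q_0(v+Y)-Q_0(v)+\tfrac g2\|B-3d\|^2\simeq\tfrac g2\|B-3d+2y\|^2+2g\langle3d-b,y\rangle-2g\langle|v|^2,y\rangle .
\]
The second term on the right has mean zero. The third contributes $O_\prec(g^{7/4}k^{-5/2}\cE)$, by Lemma~\ref{lem:stoch}. So \eqref{eq:J} gives $J(u)\ge\mathcal F_*+\cE'$ up to negligible terms, where
\[
\cE'=\langle\Phi,A\Phi\rangle+\E\big(\|v+Y\|_+^2+\tfrac g2\|B-3d+2y\|^2\big).
\]
By \eqref{eq:CO}, $\cE\prec g^2+\cE'$. For small $\varepsilon$ the negligible terms are thus bounded by $\cE'/2+C\aa^{2+\delta}$. This proves the lower bound.

For the upper bound take $\Phi=\sqrt{r+3d}$ and $u=-\xi$. All inequalities above become equalities, and $B-3d+2y=|Y|^2+2\Phi\cdot(Y_{1/2}-Y)$. By \eqref{eq:CO}, \eqref{eq:Y} and hypercontractivity, $\cE'\prec g^5k^{-4}+g^3\le C\aa^{2.3}$. Hence $J(-\xi)\le\mathcal F_*+C\aa^{2+\delta}$. The event $\Phi+X-Y\notin\cD$ has probability $\pi_0$ smaller than any power of $\aa$. Conditioning on its complement turns a relative entropy $H$ into at most $(H+\ln2)/(1-\pi_0)$, and changes $\E\cW$ by $O(\aa^{10})$. The conditioned law is admissible in the Gibbs principle for $\mathcal F(\Phi)$. \qed

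\section{Lower temperatures}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
With $\beta=1$ the allowed error is $C\mathsf e$, where $\mathsf e=\aa^{8/5}\vr^{11/5}$. By Theorem~\ref{thm:main} we may assume that $\vr$ exceeds a large constant. If $\mathsf e\ge1$, we use $f_0\ge-C$ and bound $f$ by the ground state energy density, which is at most $4\pi\aa\vr^2(1+C(\vr\aa^3)^{1/3})$ \cite{Dy,LSY}.

Otherwise $\vr\le\aa^{-8/11}$. Take $\mu_0=0$ and $0\le r\le4\vr$. Restrict \eqref{eq:easy} to $\phi=\sqrt r+\chi$ with $\|\chi\|_\infty\le\Omega^3$. Apply Lemma~\ref{lem:mayer} with $M^2\prec\vr$, the bound $\langle\phi,A\phi\rangle\le\|\chi\|_+^2$, and Jensen's inequality for $\E_0$ conditioned on this set. We have $\E_0\cV=-P_1+O(g\vr k)$. On this set both first derivatives of $\sv$ are $\prec g\vr$, so $\cV_2\prec g^2\vr^2$. With Lemma~\ref{lem:finite},
\[
P(\mu)\ge P_0+P_1-O_\prec(\aa\vr k+\aa^2\vr^2+\aa^{11/5}\vr^3+\aa^3\vr^4)\ge P_0+P_1-C\mathsf e .
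\]
For these $\mu$ it follows that $\mu\vr-P(\mu)\le f_0+\frac g2(2\vr^2-\vr_0^2)+C\mathsf e$. The concave function $\mu\vr-P(\mu)$ has its maximum in this range. Indeed, it increases up to $r=0$, where the density is bounded by Lemma~\ref{lem:moments}. At $r=4\vr$ it is smaller than $-P_0\le-P(0)$.
\end{proof}

\appendix
\section{Two-body estimates}\label{app:two}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
i) Let $l(\om)$ count the successive times in $I$ at which $\om$ has moved a further distance $\aa$, and put $\kappa=1+\aa^2l/\tau$. The waiting times are independent and distributed as $\aa^2\mathsf t$, for a fixed random variable $\mathsf t>0$. For a large constant $\lambda$, the probability of $l\ge j$ is at most $e^\lambda(\E e^{-\lambda\aa^2\mathsf t/\tau})^j\le e^{\lambda-3j\aa^2/\tau}$. So $\E e^{2\kappa}\le C$. The set in question is covered by $1+l(\om)+l(\om')$ balls of radius $C\aa$.

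ii) In $\mathbb R^3$ the probability of ever meeting is at most $R_0/|x|$, and the other periodic images add at most $Ce^{-cL^2}$. By i), $\int w_\tau\le C\aa\tau$. Now split $\int w_\tau w_1$ at $|x|=\sqrt\tau$.

iii) The resolvent $\mathsf R_\lambda=(\lambda-2\Delta)^{-1}$ has kernel $e^{-\varkappa|x|}/(8\pi|x|)$, where $\varkappa=\sqrt{\lambda/2}$. With $\mathsf T_\lambda=V-V(\lambda-2\Delta+V)^{-1}V$,
\[
e^{2\Delta}-e^{2\Delta-V}=\frac1{2\pi i}\int e^\lambda\,\mathsf R_\lambda\mathsf T_\lambda\mathsf R_\lambda\,d\lambda .
\]
The contour consists of the rays $1+te^{\pm3\pi i/4}$, on which $\|\mathsf R_\lambda u\|_{C^2}\le C\|u\|_{C^2}/|\lambda|$. By approximation we may assume that $u,\tilde u$ have compact support.

Let $\mathsf H$ be $H^1(\{|x|<2R_0\})$ with squared norm $R_0^{-3}\int(|u|^2+R_0^2|\nabla u|^2)$. The form of $\mathsf T_0$ is $\inf_w\int(2|\nabla w|^2+V|u-w|^2)$. Taking for $w$ a cutoff of $u$ shows $\|\mathsf T_0\|_{\mathsf H\to\mathsf H^*}\le C\aa$. The function $\mathsf T_01$ is nonnegative and radial, with integral $g$. For $|\varkappa|\aa\le c$, the kernel of $\mathsf R_\lambda-\mathsf R_0+\varkappa/(8\pi)$ has norm at most $C|\lambda|\aa$ in $\mathsf H\otimes\mathsf H$. Iterating $\mathsf T_\lambda=\mathsf T_0-\mathsf T_0(\mathsf R_\lambda-\mathsf R_0)\mathsf T_\lambda$ gives
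\[
\mathsf T_\lambda=\mathsf T_0+\frac\varkappa{8\pi}|\mathsf T_01\rangle\langle\mathsf T_01|+O(\aa^3|\lambda|).
\]
Expand two test functions at the origin. Their linear parts are orthogonal to $\mathsf T_01$, so
\[
\int\tilde\varphi\,\mathsf T_\lambda\varphi=\Big(g+\frac{g^2\varkappa}{8\pi}\Big)\tilde\varphi(0)\varphi(0)+O(\aa^3|\lambda|\|\varphi\|_{C^2}\|\tilde\varphi\|_{C^2}).
\]
For $|\varkappa|\aa>c$, cut the test functions off at distance one and use $\mathsf T_\lambda=\mathsf R_\lambda^{-1}-\mathsf R_\lambda^{-1}(\lambda-2\Delta+V)^{-1}\mathsf R_\lambda^{-1}$. This gives a bound polynomial in $|\lambda|$ and uniform in $V$, so that part of the contour contributes $O(e^{-c/\aa^2})$. Finally, $(\mathsf R_\lambda u)(0)$ is the Laplace transform of $u[t]$, and $\varkappa/(8\pi)=\int_0^\infty(1-e^{-\lambda t})(8\pi t)^{-3/2}dt$. Inverting the Laplace transform proves the claim.
\end{proof}

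\section{Gaussian computations}\label{app:gauss}

We prove Lemma~\ref{lem:gauss}. In case (II) we have $G=G_0$, and $\sD$ is exponentially small in $\Omega$; only the computation of $I_4$ below is needed. Everything else concerns case (I).

Write $\int_p=(2\pi)^{-3}\int dp$, $\gamma=(e^{p^2}-1)^{-1}$ and $\langle x\rangle=1+|x|$. Since $L=\aa^{-100}$, the momentum sums below may be replaced by integrals with error $O(\aa^{10})$. In the presence of a factor $T^{1/2}$ we may drop $\Pi$, with error $O(e^{-c\Omega^2})$. Here \emph{negligible} refers to the errors in \eqref{eq:gauss}.

For $|p|\le1$ and $0\le m\le1$, the derivatives of order $j$ of $(A_++m^2T)^{-1}$ are bounded by $C_j(|p|+k)^{-j}(p^2+k^2+m^2)^{-1}$. At larger momenta we integrate by parts once in each variable. For $0\le\sigma\le2$, the kernel of $\Pi T^\sigma(A_++m^2T)^{-1}$ is therefore
\begin{equation}\label{eq:kernel}
\prec\langle x\rangle^{-1}\langle kx\rangle^{-5}+\prod_{i=1}^3\langle x_i\rangle^{-1}\prec\langle x\rangle^{-1}.
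\end{equation}
Its $L^3$ and $L^4$ norms are $\prec1$. Since $G\le G_0$, it follows that $\sV(\wick{U_3})+\sV(\wick{U_4})\prec g^2$. In the same way, the kernel of $\Pi T^\sigma(T^s-T^{1/2})G_0$ has $L^1$ norm $\prec1$.

\subsection{Freezing the background}

Let $G^x$ be the operator $G$ for the constant background $\Phi(x)$, and put $m^2=2g|\Phi(x)|^2$. Let $\delta_x=\Pi T^\sigma\delta(\cdot-x)$ with $\sigma\in[0,1]$, and
\[
H_x=T^{1/2}G^x\delta_x,\qquad j_x=2g\big(\Phi\Phi^{\rm t}-\Phi(x)\Phi(x)^{\rm t}\big)H_x .
\]
The resolvent identity reads $(G-G^x)\delta_x=-GT^{1/2}\Pi j_x$. The symbol bounds give
\[
|H_x(x+w)|\le C\langle w\rangle^{-1}\langle kw\rangle^{-5},\qquad
\sqrt g\,|\Phi(x)^{\rm t}H_x(x+w)|\le C\langle w\rangle^{-2}\langle kw\rangle^{-5}.
\]
Define
\[
\Theta(x)^2=gk^{-2}\int|\Phi(x+w)-\Phi(x)|^2\langle w\rangle^{-4}\langle kw\rangle^{-8}dw .
\]
Then $\|\Theta\|\le Cg^{1/2}k^{-3/2}\|\nabla\Phi\|$ and $\|\Theta\|_\infty\prec(g/k)^{1/2}$. With $\Phi'=\Phi-\Phi(x)$ we have $j_x=2g(\Phi\Phi'^{\rm t}+\Phi'\Phi(x)^{\rm t})H_x$. Use $\|G^{1/2}T^{1/2}\Pi\Phi\|\le(2g)^{-1/2}$ for the first term and $\|G^{1/2}\|\le C/k$ for the second. This gives $\|G^{1/2}T^{1/2}\Pi j_x\|_{L^2}\le C\Theta(x)$. By Sobolev's inequality and interpolation,
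\begin{equation}\label{eq:L3}
\|(G-G^x)\delta_x\|_{L^3}\prec k^{-1/2}\Theta(x).
\end{equation}

Using the resolvent identity twice, we also get
\[
\Big|\int\delta_x(G-G^x)\delta_x\Big|\le\Big|\int H_x^{\rm t}j_x\Big|+C\Theta^2
\le C\Theta^2+C\sqrt g\int|\Phi'(x+w)|\langle w\rangle^{-3}\langle kw\rangle^{-10}dw .
\]
The last term has norm at most $Cg^{1/2}k^{-1}\|\nabla\Phi\|$. The left side is also $\prec g^{1/2}$ by \eqref{eq:D}, so $\Theta^2$ can be replaced by $O_\prec(g^{1/4}\Theta)$. Thus freezing changes $\sD$ by $O_\prec(g^{3/4}k^{-3/2}\|\nabla\Phi\|)$ in norm. In the direction $\Phi(x)$, the frozen matrix has the eigenvalue
\[
\frac12\int_p\Big(\gamma-\frac T{A_++m^2T}\Big)=\frac m{8\pi}+O\big(m^2+\min(k,k^3/m^2)\big).
\]
Its other eigenvalue is $O(k)$. Since $|\Phi|\min(k,k^3/m^2)\le k^2g^{-1/2}\le g^{3/4}$, we obtain \eqref{eq:D1}.

\subsection{The determinant}

Let $\mathsf A=(TG_0)^{-1}$ and $\mathsf M=2g\Phi\Phi^{\rm t}$. Apply the Golden--Thompson inequality, extending $\mathsf A$ to $\cB^\perp$ by a constant that tends to infinity. This gives
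\[
2L^3\cL=\int_0^\infty\Tr_\cB\big(e^{-t\mathsf A}-e^{-t(\mathsf A+\Pi\mathsf M\Pi)}\big)\frac{dt}t
\ge\int_0^\infty\Tr\big(\Pi e^{-t\mathsf A}(1-e^{-t\mathsf M})\big)\frac{dt}t ,
\]
with equality for constant $\Phi$. The right side is $\int dx\int_p\ln(1+m^2TG_0)$. Replacing $TG_0$ by $\gamma$ costs $O_\prec(k^3L^3)$. Comparing $\gamma$ with $p^{-2}$ gives
\[
\frac12\int_p\big[\ln(1+m^2\gamma)-m^2\gamma\big]=-\frac{m^3}{12\pi}-\frac{m^4}4\int_p(\gamma^2-|p|^{-4})+O(m^5).
\]
Errors $O_\prec(g^2\|b\|^{1/2})$ are negligible. Up to negligible terms, therefore,
\begin{equation}\label{eq:det}
\cL-gn\|\Phi\|^2\ge\fint e(|\Phi|^2)-g^2r^2\int_p(\gamma^2-|p|^{-4}),
\end{equation}
with equality for constant $\Phi$.

\subsection{Reduction of $\cS$ to a constant background}

Let $\sV_0$ be defined like $\sV$, with $G_0$ in place of $G$, also in the Wick ordering. Wick polynomials of different degrees are orthogonal, so we treat them separately.

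Write $U_2=\langle\chi,\sn\chi\rangle$. The factor $\ell_s-\ell_{1/2}$ shows that $\sn=A\sn_1+\sn_1^{\rm t}A$ with $\|\sn_1\|\prec g$. In particular $\sV(U_2)\prec g^2$. Since $\Tr\sn G_0=0$,
\[
L^3(\sV(U_2)-\E U_2)=\tfrac14\Tr(\sn G)^2+\tfrac12\Tr\sn D,\qquad D=G_0\sm G_0-G_0\sm D .
\]
The operator $G_0\sm D$ is symmetric, so $\Tr\sn G_0\sm D\prec g^2\Tr D$. Also
\[
0\le\Tr(\sn G_0)^2-\Tr(\sn G)^2\le2\Tr\sn G_0\sn D\prec g^2(\Tr D+\|ADA\|\Tr G_0).
\]
By \eqref{eq:D} we conclude that $\sV(U_2)-\E U_2=\sV_0(Q)-\sV_0(Q_0)+O_\prec(g^{5/2})$. In position space, each term of this difference contains two propagators from $x$ to $x'$. One has $L^1$ norm $\prec1$ and the other obeys \eqref{eq:kernel}. Hence replacing $\Phi(x')$ by $\Phi(x)$ costs $O_\prec(g^2k)$.

The two vertices of $\cV_2$ are joined by heat kernels of duration at most one. In $\E\cV_2$ we may therefore replace $G$ by $G_0$ and freeze $\Phi$, at cost $O_\prec(g^{5/2}+g^2k)$. After freezing, these terms and the previous ones are polynomials in $|\Phi(x)|^2$ with coefficients $\prec g^2$. So we may put $\Phi=\sqrt r$ in them.

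By \eqref{eq:D} and $\|D\|\le Ck^{-2}$ we have $\|D\delta_x\|_{L^4}^4\prec g^{3/2}k^{-2}$. H\"older's inequality gives $\sV(\wick{U_4})-\sV_0(\wick{U_4})\prec\aa^{0.04}g^2$.

The terms of $\sV(\wick{U_3})$ contain $\Phi(x)$, $\Phi(x')$ and three propagators. By \eqref{eq:L3}, replacing $G$ by $G^x$ costs
\[
\prec g^2\fint(k^{-1/2}\Theta+k^{-3/2}\Theta^3)\prec g^{5/2}k^{-2}\|\nabla\Phi\|+g^{7/2}k^{-5}\|\nabla\Phi\|^2 .
\]
By \eqref{eq:kernel}, replacing then $\Phi(x')$ by $\Phi(x)$ costs $O_\prec(g^2k^{-1}\|\nabla\Phi\|)$. These errors are negligible. Up to negligible terms we have shown that
\begin{equation}\label{eq:S}
\cS=\cS_0+\fint\Sigma(|\Phi|^2).
\end{equation}
Here $\cS_0=\E_0\cV_2+\sV_0(\wick{Q+U_3+U_4})-\sV_0(Q_0)$ is evaluated at $\Phi=\sqrt r$, and $\Sigma(s)=\sV(\wick{U_3})-\sV_0(\wick{U_3})$ at $\Phi=\sqrt s$.

\subsection{Evaluation}

At $\Phi=\sqrt r$ we have $\sv=-P_1+\frac g2\wick{(\tilde\psi\psi-r)^2}_n$, and $\E_0q_s=n+O(k)$. Let $\sv_{ij}$ be the derivative $\partial_{\tilde\psi}^i\partial_\psi^j$ of $\frac g2(\tilde\psi\psi-r)^2$ at $\tilde\psi=\psi=\sqrt r$. Between two vertices at time distance $t$, the Gaussian contractions are $\Pi T^{1\pm t}G_0$. The functional $\cV_2$ supplies exactly the terms in which one or two lines $\Pi T^{1+t}G_0$ are replaced by $T^t$. By Wick's theorem and the binomial formula, the lines combine to
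\[
\sum_{i+j\ge2}\frac{\sv_{ij}\sv_{ji}}{i!\,j!}\,\sG_-^i\sG_+^j,\qquad\sG_+=T^t+\Pi T^{1+t}G_0,\quad\sG_-=\Pi T^{1-t}G_0,
\]
where operators are identified with their convolution kernels. Hence $\cS_0=g^2(r^2I_2+rI_3+I_4)+O_\prec(g^2k)$, with $I_j=\fp\int_0^1(1-t)\int\iota_j\,dx\,dt$ and
\[
\iota_2=\sG_+\sG_-+\tfrac12\sG_+^2+\tfrac12\sG_-^2-2\sY_0^2,\qquad\iota_3=2\sG_+\sG_-(\sG_++\sG_-),\qquad\iota_4=\sG_+^2\sG_-^2 .
\]
Here $\sY_m$ denotes the kernel of $T/(A_++m^2T)$.

We first remove $\Pi$. For $1-t\ge1/\Omega$ this changes the kernels by exponentially small amounts in every Sobolev norm. For $1-t\le1/\Omega$ we have $|\int\iota_j|\le C((1-t)^{-3/2}+|\ln\aa|)$, with or without $\Pi$. So $I_j$ changes by $O(\Omega^{-1/3})$. Removing $R$ then changes $\sG_\pm$ by smooth functions that are $O(\min(k,|x|^{-1}))$. It produces $\sG_t$ and $\sG_{1-t}$, where
\[
\sG_t=\sum_{j\ge0}e^{\mu_0(j+t)}h_{j+t}.
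\]
The effect on $I_2$ and $I_4$ is $O_\prec(k)$. By the symmetry $t\leftrightarrow1-t$, the weight $1-t$ may now be replaced by $1/2$. Up to these errors, Lemma~\ref{lem:constants} below gives $g^2I_4=\aa^2F(e^{\mu_0})/(4\pi^{5/2})$, and integration in momentum space gives $I_2=\frac12\int_p[\gamma(1+\gamma)+\gamma p^{-2}-2\gamma^2]$. Together with the last term of \eqref{eq:det}, the coefficient of $-r^2$ in \eqref{eq:gauss} is
\[
\frac{g^2}2\int_p\Big[\gamma(1+\gamma)+\frac\gamma{p^2}-\frac2{|p|^4}\Big]=\frac{3g^2\zeta(\frac12)}{2(4\pi)^{3/2}}=12\sqrt\pi\,\zeta(\tfrac12)\aa^2 .
\]
We used an integration by parts and $\int_0^\infty x^{-1/2}[(e^x-1)^{-1}-x^{-1}]dx=\sqrt\pi\,\zeta(\frac12)$.

In $I_3$ and $\Sigma$ we split the space integral at $|x|=\lambda=\aa^{-1/4}$. Inside, removing $R$ changes $I_3$ by $O(k\lambda)$, and \eqref{eq:D} bounds the contribution to $\Sigma$ by $O_\prec(g^{5/2}\lambda)$. Outside, each propagator obeys \eqref{eq:kernel} and differs from the corresponding $\sY_0$ or $\sY_m$ by $O_\prec(1)$ in $L^2$. Replacing it costs $O_\prec(\lambda^{-1/2})$ in the integral. Without the time smoothing, the cubic vertex is $2g\sqrt s\,\chi_1(\chi_1^2+\chi_2^2)$, where $\chi_1,\chi_2$ are the real and imaginary parts of $\chi$. With $m^2=2gs$ and the constant $\mathsf c$ of Lemma~\ref{lem:constants}, we obtain up to negligible terms
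\begin{align*}
g^2I_3&=8\aa^2(\ln\lambda+\mathsf c)+2g^2\int_{|x|>\lambda}\sY_0^3,\\
\Sigma(s)&=\frac{g^2s}4\int_{|x|>\lambda}(6\sY_m^3+2\sY_m\sY_0^2-8\sY_0^3).
\end{align*}

The kernel $\sY_m$ differs from $e^{-m|x|}/(4\pi|x|)$ by two terms. One is bounded in $L^2$. The other has symbol at most $1(|p|\le2k)/(p^2+m^2)$; it is $O(k^2/m^2)$ in $L^3$, and $O(k)$ in $L^\infty$ if $m=0$. For $m\ge k$, replacing first $\sY_m$ and then $\sY_0$ gives
\[
\int_{|x|>\lambda}(6\sY_m^3+2\sY_m\sY_0^2)=-\frac{8\ln(m\lambda)+8\gamma_{\rm E}+6\ln3}{16\pi^2}+O_\prec\Big(\lambda^{-1/2}+m\lambda+\frac km\Big),
\]
where $\gamma_{\rm E}$ is Euler's constant. After multiplication by $g^2s$ the error is negligible. For $m<k$ we have $s\le k^2/g$, and after this multiplication both sides are negligible. In the resulting formula for $\Sigma$, we may replace $s=|\Phi|^2$ by $r$ at cost $O_\prec(g^2|b|^{1/2})$. Thus $I_3$ and $\Sigma$ contribute
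\[
-\aa^2r\big(4\ln(2gr)+8\gamma_{\rm E}+6\ln3-8\mathsf c\big)=-\aa^2r\big(4\ln(2gr)+\mathfrak c+2\big)
\]
to \eqref{eq:S}. The three contributions add up to $P_2$, which proves \eqref{eq:gauss}. \qed

\section{Two integrals}\label{app:constants}

\begin{lemma}\label{lem:constants}
We have $\fp\int_0^1\int\sG_t^2\sG_{1-t}^2\,dx\,dt=4(4\pi)^{-9/2}F(e^{\mu_0})$. For $\mu_0=0$ and $\lambda\ge1$,
\[
16\pi^2\fp\int_0^1\int_{|x|\le\lambda}\sG_t^2\sG_{1-t}\,dx\,dt=\ln\lambda+\mathsf c+O(e^{-c\lambda}),\qquad
\mathsf c=\gamma_{\rm E}+\frac32\ln2+\frac{\mathfrak s}{2\pi}.
\]
\end{lemma}
\begin{proof}
We have $\int\prod_{i=1}^4h_{t_i}=(4\pi)^{-9/2}q^{-3/2}$, where $q=t_1t_2(t_3+t_4)+t_3t_4(t_1+t_2)$. In our sum $t_1,t_2\in\mathbb N_0+t$ and $t_3,t_4\in\mathbb N-t$. Then $q$ is quadratic in $t$, with $q''=-2\sum t_i$. A primitive of $q^{-3/2}$ is $-2q'/(\mathsf d\sqrt q)$, where $\mathsf d=q'^2-2qq''$ is constant. Consecutive terms telescope, leaving the endpoints at which some $t_i$ vanishes. If two of them vanish, the finite part is zero. If only $t_1$ vanishes, then $q'=2t_3t_4$ and $\mathsf d=4t_3t_4(t_2+t_3)(t_2+t_4)$. Such an endpoint contributes $[\sqrt{t_2t_3t_4}\,(t_2+t_3)(t_2+t_4)]^{-1}$, with weight $e^{\mu_0\sum t_i}$. Each of the four times thus yields one copy of $F$.

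For $\mu_0=0$, the Fourier series in $t$ shows that $\sG_t(x)=(4\pi|x|)^{-1}+O(e^{-c|x|})$ for $|x|\ge1$. So the second formula holds with some constant $\mathsf c$. To find it, write the three times as $u-w$, $v-w$, $w$, with $u,v\in\mathbb N$ and $0<w<\min(u,v)$. Then $16\pi^2\int h_{u-w}h_{v-w}h_w=(4\pi)^{-1}(uv-w^2)^{-3/2}$. The $w$-integral of $(uv-w^2)^{-3/2}$ is $[v\sqrt{u(v-u)}]^{-1}$ for $u<v$, and has finite part zero for $u=v$. With the cutoff $\max(u,v)\le\lambda^2$ in place of $|x|\le\lambda$, the integral would therefore be
\[
\ln\lambda+\frac{\gamma_{\rm E}}2+\frac{\mathfrak s}{2\pi}+o(1).
\]
The difference between the two cutoffs is a Riemann sum, to which the diagonal $u=v$ contributes $o(1)$. Rescale $u,w,|x|^2$ by $v$, for $u<v$. The limiting measure is $\frac{dv}{2v}$ times the probability measure $\pi^{-1}(u-w^2)^{-3/2}du\,dw$ on $0<w<u<1$. Given $(u,w)$, the point $x$ has density proportional to $e^{-|x|^2/(4\sigma)}$, where $\sigma=w(1-w)(u-w)/(u-w^2)$. The difference thus converges to
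\[
-\tfrac12\E\ln|x|^2=-\tfrac12(\E\ln\sigma+2-\gamma_{\rm E}).
\]
Substituting $u-w^2=w(1-w)/y^2$, and writing $y_0=\sqrt{w/(1+w)}$, we get
\[
\E\ln\sigma=\frac2\pi\int_0^1\frac{dw}{\sqrt{w(1-w)}}\int_{y_0}^1\ln\big(w(1-w)(1-y^2)\big)\,dy .
\]
Taken over $0<y<1$, the double integral is $-2\pi(1+\ln2)$. Taken over $0<y<y_0$, it is
\[
\int_0^1\frac{\ln w-2+\ln\frac{1-w}{1+w}}{\sqrt{1-w^2}}\,dw+\int_0^1\frac{2\operatorname{arsinh}\sqrt w}{\sqrt{w(1-w)}}\,dw=-\frac\pi2\ln2-\pi,
\]
because the last logarithm and the last integral contribute $\mp4$ times Catalan's constant. Hence $\E\ln\sigma=-2-3\ln2$, which gives the stated value of $\mathsf c$.
\end{proof}

Numerically, $\frac12+\gamma_{\rm E}-\mathsf c-\frac12\ln(4\pi)\approx-0.5441$. This agrees with the matching constant $C_1$ found by formal perturbation theory in \cite{AT}.

\end{document}
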